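\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\bbc{{\mathbb C}} \def\bbr{{\mathbb R}} \def\bbh{{\mathbb H}}
\def\ep{\epsilon} \def\bc{{\mathbf c}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}
\title{The local Szeg\H o condition for orthogonal polynomials with unbounded recurrence coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an arbitrary determinate moment problem we give a necessary and sufficient condition on the recurrence coefficients for the logarithm of the weight to be integrable near a given point. As an application, the summability hypothesis of Aptekarev and Geronimo is replaced by an optimal square summability hypothesis. Their formula for the weight is shown to hold in measure with no summability at all. Asymptotics for the polynomials are also obtained.
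\end{abstract}

\section{Introduction}
Given $a_n>0$, $n\ge1$, and $b_n\in\bbr$, $n\ge0$, define polynomials by
\begin{equation}\label{rec}
a_{n+1}p_{n+1}(x)+b_np_n(x)+a_np_{n-1}(x)=xp_n(x),\qquad p_0=1,\quad p_{-1}=0.
\end{equation}
We assume throughout that the moment problem is determinate. The $p_n$ are then orthonormal for exactly one probability measure $\mu$, and $\mu'$ denotes the density of its absolutely continuous part. Aptekarev and Geronimo \cite{ag} found $\mu'$ when $a_n\to\infty$, $a_{n+1}/a_n\to1$, $b_n/2a_n$ has a limit in $(-1,1)$, and
$$
\bc_n=\Big(\frac{a_{n+1}}{a_n},\ \frac1{a_n},\ \frac{b_n}{a_n}\Big)
$$
is of bounded variation. In that case $\mu$ is absolutely continuous (see also \cite{jm}), and their formula can be written as
\begin{equation}\label{formula}
\mu'=\lim_{n\to\infty}\mu_n',\qquad
\mu_n'(x)=\frac{\sin\theta_n}{\pi a_n|p_n(x)-e^{-i\theta_n}p_{n-1}(x)|^2},
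\end{equation}
where $x=b_n+2a_n\cos\theta_n$ and $0<\theta_n<\pi$. This has since been extended to periodic modulations \cite{sw}, to conditions on higher differences \cite{st}, and to critical cases \cite{st2}; see also \cite{ya}. Each of these extensions requires some error term to lie in $\ell^1$.

For bounded coefficients the natural scale is known to be $\ell^2$. Square summable perturbations were treated in \cite{dk,ki,ks}, higher order sum rules in \cite{npvy}, and square summable variation by Denisov \cite{den} and then in \cite{ksh,ll}. The conclusion there is the local Szeg\H o condition, that is, local integrability of $\log\mu'$. On the whole line, Bessonov and Denisov \cite{bd} characterized the canonical systems with $\int(1+x^2)^{-1}\log\mu'\,dx>-\infty$. By Krein's criterion, no determinate moment problem has that property.

Our main result, Theorem~\ref{iff}, characterizes the local Szeg\H o condition with no assumption on the coefficients beyond determinacy. The function $\log\mu'$ is integrable near $x_0\in\bbr$ if and only if there are a disc $D$ centered at $x_0$ and analytic functions $\zeta_n$ on $D$ with $\Im\zeta_n>0$ such that
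\begin{equation}\label{crit}
\sum_n\ \sup_{z\in D}\frac{|\zeta_n(z)+a_n^2/\zeta_{n-1}(z)+b_n-z|^2}{\Im\zeta_n(z)}<\infty .
\end{equation}
The theorem also gives an equivalent test with no auxiliary functions, which is a square summable counterpart of Remling's theorem \cite{re} on reflectionless limits. To our knowledge both criteria are new even for bounded coefficients. One consequence is that the local Szeg\H o condition survives every $\ell^2$ change of the $b_n$. This proves the conjecture of Kiselev, Last and Simon \cite{kls2}, that such changes preserve absolutely continuous spectrum, on every interval where the unperturbed weight satisfies that condition.

In Section~3 we return to \eqref{formula}. Cut the integers into consecutive blocks on which $\sum1/a_n$ is about one, and let $\eta_k$ be the variation of $\bc_n$ on the $k$th block. The hypothesis of \cite{ag} is $\sum\eta_k<\infty$. We show that \eqref{formula} holds in measure as soon as $\eta_k\to0$. If $\sum\eta_k^2<\infty$, the local Szeg\H o condition holds and the logarithms converge in $L^1_{\rm loc}$. The same improvement is made to the higher difference conditions of \cite{st} with period one, and the square summability condition is shown to be optimal.

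The use of an approximate solution in the complex plane, together with semicontinuity of the entropy, comes from \cite{ki,ks,den}. The model for convergence in measure is Khrushchev's work \cite{kh} on the unit circle. For necessity we use the principle behind Glaeser's inequality \cite{gl}: a function that is bounded below and has bounded second derivative has a controlled gradient.

\section{General Coefficients}

Let $\bbh$ be the open upper half-plane. In all estimates $z=x+iy$ lies in a bounded set, and $C,c>0$ do not depend on $z$ or on the indices. Matrices of determinant one act on $\bbc^2$ and, as M\"obius maps, on the Riemann sphere. The operator norm of a matrix $X$ is $|X|$. Put
$$
U(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad
B_n=\begin{pmatrix}-b_n/a_n&-a_n\\1/a_n&0\end{pmatrix},\quad
\mathcal J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
$$
and $A_n=U(z)B_n$, so that $A_nw=z-b_n-a_n^2/w$. For $y>0$ let
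$$
G_{jk}(z)=\int\frac{p_jp_k\,d\mu}{t-z},\qquad
\ell_n=\frac{a_{n+1}p_{n+1}}{p_n},\qquad r_n=\frac{a_{n+1}G_{n+1,0}}{G_{n0}} .
$$
We recall some standard facts \cite{ak}. Both $\ell_n\in\bbh$ and $r_n\in-\bbh$ solve $w_n=A_nw_{n-1}$, and
$$
G_{jk}=p_jG_{k0}\ \ (j\le k),\qquad G_{nn}=\frac1{r_n-\ell_n},\qquad
\Im\ell_n=\frac y{|p_n|^2}\sum_{j\le n}|p_j|^2 .
$$
By determinacy, $\sum1/\Im\ell_n=\infty$ and the Weyl discs $(A_N\cdots A_{n+1})^{-1}(-\bbh)$ shrink to $r_n$ as $N\to\infty$.

Set $\Pi_n(w)=((A_n\cdots A_1)^{-1}w-\ell_0)^{-1}$. Then $\Pi_n(r_n)=G_{00}$, and $|\Pi_n|\le1/y$ on $-\bbh$. For real $z$, the map $\Pi_n$ is a hyperbolic isometry of $-\bbh$ onto $\bbh$, with
\begin{equation}\label{pi}
\Im\Pi_n(w)=\frac{|\Im w|}{|a_{n+1}p_{n+1}-wp_n|^2}.
\end{equation}

We shall also use the matrices
$$
M(\ell,r)=\frac1{r-\ell}\begin{pmatrix}\ell r&\frac{\ell+r}2\\ \frac{\ell+r}2&1\end{pmatrix}
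$$
and
$$
M_n=M(\ell_n,r_n)=\begin{pmatrix}a_{n+1}^2G_{n+1,n+1}&a_{n+1}G_{n,n+1}-\frac12\\ a_{n+1}G_{n,n+1}-\frac12&G_{nn}\end{pmatrix}.
$$
They satisfy $\det M=-1/4$, $\Im M_n\ge0$, and $M(A\ell,Ar)=AM(\ell,r)A^t$ when $\det A=1$.

Let $d$ be the distance in $\pm\bbh$ for the metric $|dw|/|\Im w|$. Thus
$$
\tanh\frac d2=\frac{|w-w'|}{|w-\bar w'|},\qquad
2\sinh\frac d2=\frac{|w-w'|}{\sqrt{\Im w\Im w'}},\qquad
\Big|\log\frac{\Im w}{\Im w'}\Big|\le d .
$$
By the Schwarz--Pick lemma, $e^{d(h(z),h(i))}\le C/y$ for analytic $h:\bbh\to\pm\bbh$. For $w,w'\in\bbh$ and $y>0$ we have
\begin{equation}\label{contr}
d(w+z,w'+z)\le d(w,w')-\frac y{y+\Im w'}\tanh\frac{d(w,w')}2 .
\end{equation}
Indeed, translation multiplies $\sinh(d/2)$ by at most $1-\frac12y/(y+\Im w')$, and the mean value theorem gives \eqref{contr}. Also, since $|M|\le(1+|\ell|^2)^{1/2}(1+|r|^2)^{1/2}/|r-\ell|$,
\begin{equation}\label{mbound}
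|M(\ell,r)|\le4\min\{\cosh d(\ell,i),\ \cosh d(r,-i)\},\qquad \ell\in\bbh,\ r\in-\bbh .
\end{equation}

Let $D$ be a disc centered on $\bbr$ and let $D^+=D\cap\bbh$. Each $\chi\in C_c^\infty(D\cap\bbr)$ has an extension $\tilde\chi\in C_c^\infty(D)$ such that $\bar\partial\tilde\chi$ vanishes to infinite order on $\bbr$. If $h$ is analytic in $D^+$ and $|h|\le Ly^{-m}$, Stokes' theorem gives
\begin{equation}\label{pair}
\langle\chi,h\rangle:=\lim_{y\downarrow0}\int\chi(x)h(x+iy)\,dx=2i\iint_{\bbh}h\,\bar\partial\tilde\chi\,dA .
\end{equation}
Hence $|\langle\chi,h\rangle|\le CL$, and $\langle\chi,h\rangle$ is continuous under pointwise convergence of functions obeying one such bound. Moreover $\langle\chi,\phi h\rangle=\langle\chi\phi,h\rangle$ for $\phi$ analytic in $D$.

Call a sequence $\omega_n>0$, $n\ge1$, a \emph{scale} if it is bounded and not summable. A scale cuts the positive integers into consecutive blocks $I_1,I_2,\dots$, each as short as possible subject to $\sum_{I_k}\omega_n\ge1$. Put
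$$
\|\delta\|^2=\sum_k\Big(\sum_{n\in I_k}|\delta_n|\Big)^2,\qquad
\|\rho\|_*^2=\sum_k\max_{n\in I_k}|\rho_n|^2 .
$$
By the Cauchy--Schwarz inequality,
$$
\sum|\delta_n\rho_n|\le\|\delta\|\,\|\rho\|_*,\qquad
\sum|\delta_n|^2\le\|\delta\|^2\le C\sum|\delta_n|^2/\omega_n .
$$

\begin{lem}\label{damp}
Let $0<\kappa\le1$, $\kappa\omega_j\le1$, $d_j,\delta_j\ge0$ and $\rho_j=\tanh(d_j/2)$. Consider the inequality
\begin{equation}\label{step}
d_{j+1}\le d_j-\kappa\omega_j\rho_j+\delta_j .
\end{equation}
{\rm(a)} If it holds for all large $j$ and $\sum_{I_k}\delta_j\to0$, then $d_j\to0$.

\noindent{\rm(b)} If it holds for $n\le j\le N$ and $d_n=0$, then $\|\rho\|_*\le C\kappa^{-1}\|\delta\|$, both sequences being restricted to $[n,N]$. The same is true with $d_{j-1}$ in place of $d_{j+1}$ and $d_N=0$.
\end{lem}

\begin{proof}
Let $\eta_k=\sum_{I_k}\delta_j$ and fix $\varepsilon>0$. For large $k$ we have $\eta_k<\frac\kappa2\tanh\frac\varepsilon2$, so $d_j$ grows by less than $\varepsilon$ within $I_k$. Across $I_k$ it either stays above $\varepsilon$ and drops by at least $\frac\kappa2\tanh\frac\varepsilon2$, or it ends below $2\varepsilon$. Hence $\limsup d_j\le3\varepsilon$, which proves (a).

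For (b) let $\Phi(d)=2\log\cosh(d/2)$. Since $\Phi'(d_j)=\rho_j$ and $0\le\Phi''\le\frac12$,
$$
\Phi(d_{j+1})\le\Phi(d_j)-\tfrac34\kappa\omega_j\rho_j^2+\delta_j\rho_j+\tfrac14\delta_j^2 .
$$
Summation gives $\kappa\sum\omega_j\rho_j^2\le C(\|\delta\|\,\|\rho\|_*+\|\delta\|^2)$.

Let $j\in I_k\cap[n,N]$. If $n\in I_{k-1}\cup I_k$, then $\rho_j\le\eta_{k-1}+\eta_k$. Otherwise $\rho_j\le\rho_i+\eta_{k-1}+\eta_k$ for every $i\in I_{k-1}$, and we square this and average it against $\omega_i$. Therefore
$$
\|\rho\|_*^2\le C\sum\omega_j\rho_j^2+C\|\delta\|^2\le C\kappa^{-1}(\|\delta\|\,\|\rho\|_*+\|\delta\|^2),
$$
and the bound follows. The reversed case is symmetric.
\end{proof}

Now let $D$ be centered at $x_0\in\bbr$ and let $\omega$ be a scale. Let $\zeta_n:D\to\bbh$, $n\ge n_0$, be analytic with $\Im\zeta_n(x_0)\asymp1/\omega_n$. After halving $D$ we have $d(\zeta_n(z),\zeta_n(x_0))\le C$ on $D$, and so $\Im\zeta_n\asymp1/\omega_n$ there. Write $f^*(z)=\overline{f(\bar z)}$, and put
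$$
e_n=\zeta_n-A_n\zeta_{n-1},\qquad \delta_n=\omega_n\sup_D|e_n|,\qquad
\sigma_n(x)=\frac{\Im\zeta_n}{\pi|a_{n+1}p_{n+1}-\bar\zeta_np_n|^2}.
$$
Let $E_n$ be the norm $\|\cdot\|$ of the tail $(\delta_j)_{j>n}$.

\begin{thm}\label{dens}
The following hold on compact subsets $K$ of $D\cap\bbr$.

\noindent{\rm(a)} If $\sum_{I_k}\delta_n\to0$, then $\sigma_n\to\mu'$ in measure.

\noindent{\rm(b)} If $\|\delta\|<\infty$, then $\log\mu'\in L^1(K)$ and, for large $n$,
$$\int_K|\log\sigma_n-\log\mu'|\,dx\le CE_n .$$
{\rm(c)} If $\sum\delta_n<\infty$, then $\mu$ is absolutely continuous, $\mu'$ is positive and continuous, and $\sigma_n\to\mu'$ uniformly.
\end{thm}

\begin{proof}
In each case $\delta_n\to0$, so for large $n$ we have $A_n\zeta_{n-1}\in\bbh$ and $d(\zeta_n,A_n\zeta_{n-1})\le C\delta_n$. Let $0\le\chi\in C_c^\infty(D\cap\bbr)$. The functions $\Pi_n(\zeta_n^*)$ are bounded by $1/y$ and tend to $G_{00}$ in $D^+$. By \eqref{pi} their imaginary parts on $\bbr$ are $\pi\sigma_n$. Thus \eqref{pair} gives
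\begin{equation}\label{weak1}
\int\chi\sigma_n\,dx\to\int\chi\,d\mu .
\end{equation}
Since $\Pi_n$ is an isometry for real $z$, we also have $|\log(\sigma_n/\sigma_{n-1})|\le C\delta_n$. Together with \eqref{weak1} this proves (c).

For (a), fix $z\in D^+$. By \eqref{contr}, the distances $d_j=d(\ell_{j-1},\zeta_{j-1})$ satisfy \eqref{step} with $\kappa=cy$ and errors $C\delta_j$. Hence $d(\ell_n,\zeta_n)\to0$. The Schwarz--Pick lemma then gives $e^{d(\ell_n,\zeta_n)}\le C/y$ throughout $D^+$. Consider
$$
\Theta_n=\frac{2i}{\zeta_n-\zeta_n^*}\,(1,-\zeta_n)M_n(1,-\zeta_n^*)^t
=i+2i\,\frac{\ell_n-\zeta_n}{\zeta_n-\zeta_n^*}\cdot\frac{r_n-\zeta_n^*}{r_n-\ell_n}.
$$
The first quotient on the right tends to zero and is $O(1/y)$. The second is at most $1+|\ell_n-\zeta_n^*|/\Im\ell_n\le C/y$. By Stieltjes inversion and \eqref{pair},
\begin{equation}\label{weak2}
\int\chi\,\frac{d\mu}{\sigma_n}=\Im\langle\chi,\Theta_n\rangle\to\int\chi\,dx .
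\end{equation}

If $K$ is compact and $\mu(K)=0$, then $\int_K\sigma_n\,dx\to0$ by \eqref{weak1}. Suppose instead that $K$ carries no singular mass and that $\mu'|_K$ is positive and continuous. Approximate $1_K/\mu'$ and $1_K$ from above by smooth functions. Then \eqref{weak1} and \eqref{weak2} give
$$
\limsup_{n\to\infty}\int_K\Big(\frac{\sigma_n}{\mu'}+\frac{\mu'}{\sigma_n}-2\Big)dx\le0 ,
$$
so $\sigma_n\to\mu'$ in measure on $K$. By Lusin's theorem, two sets of these kinds cover $D\cap\bbr$ up to arbitrarily small length. This proves (a).

For (b), take $n$ large and $N>n$. For $y\ge0$ define $r^N_N=\zeta_N^*$ and $r^N_{j-1}=A_j^{-1}r^N_j\in-\bbh$. Put
$$
d_j=d(r_j^N,\zeta_j^*),\qquad f_j=\frac{r_j^N-\zeta_j^*}{r_j^N-\zeta_j}.
$$
Because $|\zeta_j(z)-\zeta_j(\bar z)|\le C\Im\zeta_j(z)$, we have $|f_j|\le C\tanh(d_j/2)$, and $|f_j|=\tanh(d_j/2)$ on $\bbr$. Since $\zeta_{j-1}^*=A_j^{-1}(\zeta_j^*-e_j^*)$, the reflection of \eqref{contr} gives the reversed form of \eqref{step} with $\kappa=cy$. By Lemma~\ref{damp}(b), the analytic function
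$$
S=\sum_{j=n+1}^N\frac{e_jf_j}{\zeta_j-\zeta_j^*}
$$
satisfies
\begin{equation}\label{sbound}
|S|\le C\sum_{j=n+1}^N\delta_j|f_j|\le CE_n^2/y\qquad\text{in }D^+ .
\end{equation}

On $\bbr$ we have $1-|f_j|^2=4|\Im r_j^N|\Im\zeta_j/|r_j^N-\zeta_j|^2$, and this expression is invariant under real M\"obius maps. Using
\begin{equation}\label{partial}
\frac1{r_j^N-\zeta_j}=\frac1{\zeta_j^*-\zeta_j}+\frac{f_j}{\zeta_j-\zeta_j^*}
\end{equation}
we find
\begin{align}
\log\frac{1-|f_j|^2}{1-|f_{j-1}|^2}
&=2\log\Big|1+\frac{e_j}{r_j^N-\zeta_j}\Big|-\log\Big(1-\frac{\Im e_j}{\Im\zeta_j}\Big)\nonumber\\
&=2\Re\frac{e_jf_j}{\zeta_j-\zeta_j^*}+O(\delta_j^2).\label{sumrule}
\end{align}
Sum over $j$ and use $f_N=0$. By \eqref{sbound} and \eqref{pair},
\begin{equation}\label{entropy}
-\int\chi\log(1-|f_n|^2)\,dx\le CE_n^2 .
\end{equation}

As $N\to\infty$, $f_n$ converges boundedly in $D^+$ to $(r_n-\zeta_n^*)/(r_n-\zeta_n)$. By \eqref{pair} the boundary values converge weakly in $L^2$. The left side of \eqref{entropy} is convex and lower semicontinuous in $f_n$, so \eqref{entropy} holds for the limit as well. For this limit, $\pi\mu'=\Im\Pi_n(r_n)$ gives, almost everywhere on $\{\chi>0\}$,
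$$
|\log\sigma_n-\log\mu'|\le d(r_n,\bar\zeta_n)\le2|f_n|-\log(1-|f_n|^2).
$$
Since $|f_n|^2\le-\log(1-|f_n|^2)$ and $\log\sigma_n$ is continuous, (b) follows.
\end{proof}

The converse needs one more lemma.

\begin{lem}\label{nondeg}
If $\mu'>0$ on a set of positive length, then $d(\ell_n(i),\overline{r_n(i)})$ is bounded.
\end{lem}

\begin{proof}
Let $\lambda_n=A_n\cdots A_1(\ell_0+i)$. Then $d(\lambda_n(i),\ell_n(i))\le\log2$, so it is enough to bound
$$
q_n=\frac{|\lambda_n-r_n|^2}{\Im\lambda_n|\Im r_n|}=4\cosh^2\frac{d(\lambda_n,\bar r_n)}2
$$
at $z=i$. On $\bbr$, $q_n$ does not depend on $n$, and it is bounded on some set $K$ of positive length.

Let $dP=dx/\pi(1+x^2)$. For analytic $h:\bbh\to\bbh$, both $\Im h$ and $\Re(h/i)^{-1/2}$ are positive harmonic functions. Hence
$$
\int\Im h\,dP\le\Im h(i),\qquad \int|h|^{-1/2}dP\le\sqrt2\,|h(i)|^{-1/2}.
$$
Apply the first inequality to $\lambda_n$ and $-r_n$, and the second to $\lambda_n-r_n$. Chebyshev's inequality gives a point $x\in K$ with $q_n(i)\le Cq_n(x)$, where $C$ depends only on $P(K)$.
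\end{proof}

Every system \eqref{rec} has the natural scale
$$
\tau_n=\frac1{\Im\ell_n(i)}=\frac{|p_n(i)|^2}{\sum_{j\le n}|p_j(i)|^2}\le1 .
$$
Let $C_n$ be the real matrix of determinant one that acts by $w\mapsto\tau_n(w-\Re\ell_n(i))$. Put
$$
\hat\ell_n=C_n\ell_n,\quad \hat r_n=C_nr_n,\quad \hat A_n=C_nA_nC_{n-1}^{-1},\quad \hat M_n=C_nM_nC_n^t .
$$
Since $\hat\ell_n(i)=i$, \eqref{mbound} gives $|\hat M_n|\le C/y$. For real $\chi\in C_c^\infty(\bbr)$ define
$$
R_n(\chi)=\Re\langle\chi,\hat M_n\rangle ,
$$
and extend this linearly to complex $\chi$.

\begin{thm}\label{iff}
For $x_0\in\bbr$ the following are equivalent.

\noindent{\rm(i)} $\log\mu'$ is integrable in a neighborhood of $x_0$.

\noindent{\rm(ii)} There is a neighborhood of $x_0$ such that $\sum\tau_n|R_n(\chi)|^2<\infty$ for every smooth $\chi$ with compact support in it.

\noindent{\rm(iii)} There are a disc $D$ centered at $x_0$ and analytic $\zeta_n:D\to\bbh$, $n\ge n_0$, that satisfy \eqref{crit}.

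\noindent When these hold, the $\zeta_n$ can be chosen with $\Im\zeta_n\asymp1/\tau_n$.
\end{thm}

\begin{proof}
\emph{{\rm(i)} implies {\rm(ii)}.} We use the blocks of the scale $\tau$. By linearity we may assume $\chi\ge0$. Let $X_1,\dots,X_N$ be arbitrary real symmetric matrices and let $V_n=\mathcal J^{-1}X_n$, which has trace zero. Define vectors by
$$
v_0=C_0\binom{\ell_0}1,\quad v_n=e^{V_n}\hat A_nv_{n-1},\qquad
\psi_0=C_0\binom{r_0}1,\quad \psi_n=\hat A_n\psi_{n-1}.
$$
Let $w_n\in\bbh$ be the ratio of the components of $v_n$, and put
$$
W=\det(\psi_N,v_N)/\det(\psi_0,v_0).
$$

We first bound $W$ from below. Carry $\psi_N$ back to $n=0$ by the recurrence for $v_n$ and apply $C_0^{-1}$. Let $\tilde r\in-\bbh$ be the ratio of the components of the result. Then $g=1/(\tilde r-\ell_0)$ maps $\bbh$ into itself and $|g(i)|\le1$. Real matrices of determinant one preserve the form $\Im(\psi^{(1)}\overline{\psi^{(2)}})$, so $\Im g=\pi\mu'/|W|^2$ almost everywhere on $\bbr$. Since $\int\chi\log\Im g\le\int\chi\Im g\le C$, condition (i) gives
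\begin{equation}\label{lower}
\int\chi\log|W(x+i0)|\,dx\ge-C ,
\end{equation}
with $C$ independent of $N$ and of the $X_n$.

Next we expand $\log W$. The $n$th step multiplies the determinant by $\det(\psi_n,e^{V_n}v)/\det(\psi_n,v)$, where $v=\hat A_nv_{n-1}$. This factor equals $(\hat r_n-w_n)(\alpha w+\beta)/(\hat r_n-w)$, where $w=\hat A_nw_{n-1}$ and $\alpha,\beta$ are real. It therefore has bounded argument in $\bbh$. Hence $\log|W(\cdot+iy)|$ converges in $L^1_{\rm loc}$ as $y\downarrow0$, and the integral in \eqref{lower} is $\Re\langle\chi,\log W\rangle$. Differentiating $\log\det(\psi_n,e^{sV_n}v)$ in $s$ gives
$$
\log W=\sum_{n=1}^N\int_0^1\tr\big(X_nM(e^{sV_n}\hat A_nw_{n-1},\hat r_n)\big)\,ds .
$$

The flow $e^{sV_n}$ consists of isometries. It moves a point $w$ at a constant speed of at most $C|X_n|\cosh d(w,i)$, so it moves $\hat\ell_n$ by at most $C|X_n|/y$ for $0\le s\le1$. Also $y/\Im\ell_n\ge cy^2\tau_n$. By \eqref{contr}, the distances $d_n=d(w_{n-1},\hat\ell_{n-1})$ satisfy $d_1=0$ and
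$$
d_{n+1}\le d_n-cy^2\tau_n\rho_n+C|X_n|/y,\qquad \rho_n=\tanh(d_n/2).
$$
Lemma~\ref{damp}(b) gives $\|\rho\|_*\le Cy^{-3}\|X\|$.

By Lemma~\ref{nondeg} and \eqref{mbound}, the analytic function $w\mapsto M(w,\hat r_n)$ is bounded by $C/y$ on $\bbh$. The Schwarz lemma now yields
$$
\Big|\log W-\sum\tr(X_n\hat M_n)\Big|\le\frac Cy\sum|X_n|\Big(\rho_n+\frac{|X_n|}y\Big)\le\frac{C\|X\|^2}{y^4}.
$$
Combining this with \eqref{pair} and \eqref{lower}, we get
$$
\sum\tr\big(X_nR_n(\chi)\big)\ge-C-C\|X\|^2 .
$$
In each of the first $L$ blocks choose one index at which $|R_n(\chi)|$ is largest. Put $X_n=-\varepsilon R_n(\chi)$ at these indices and $X_n=0$ elsewhere. If $\Sigma$ is the sum of the squares of these maxima, then $\varepsilon\Sigma\le C+C\varepsilon^2\Sigma$. Taking $\varepsilon$ small and letting $L\to\infty$ gives $\|R(\chi)\|_*<\infty$, which implies (ii).

\emph{{\rm(ii)} implies {\rm(iii)}.} We have $\hat A_n=U(\tau_nz)\hat B_n$ with $\hat B_n=C_nB_nC_{n-1}^{-1}$ real. The identity $\hat M_n=\hat A_n\hat M_{n-1}\hat A_n^t$ becomes
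\begin{align}
\hat B_n\hat M_{n-1}\hat B_n^t&=U(-\tau_nz)\hat M_nU(-\tau_nz)^t\nonumber\\
&=\hat M_n+\tau_nzL_1\hat M_n+\tau_n^2z^2L_2\hat M_n ,\label{transport}
\end{align}
where $L_1,L_2$ are fixed real linear maps on matrices.

We claim that $R_n(\chi)\to0$ for every $\chi$ allowed in (ii). The $R_n(\chi)$ are bounded by \eqref{pair}. At $z=i$ the map $\hat A_n$ fixes $i$, so $\hat B_ni=(1-\tau_n)i$ and $|\hat B_n|^2=1/(1-\tau_n)$. Thus \eqref{transport} gives $|R_{n-1}(\chi)|\ge|R_n(\chi)|-C\tau_n$. If $|R_n(\chi)|\ge2\varepsilon$ with $n$ large, then $|R_j(\chi)|\ge\varepsilon$ on an interval of indices that ends at $n$ and on which $\sum\tau_j\ge\varepsilon/C$. By (ii) this happens only finitely often, which proves the claim.

Choose a real $\chi$ as in (ii) that equals $1$ near $x_0$. Choose its extension so that $\tilde\chi(\bar w)=\overline{\tilde\chi(w)}$ and $\tilde\chi=1$ on a disc $D_1$ centered at $x_0$. Let $N_n=-i\hat M_n$ in $\bbh$ and $N_n(\bar w)=\overline{N_n(w)}$. Put
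$$
Q_n(z)=\frac1\pi\iint_{\bbc}\frac{N_n(w)}{z-w}\,\bar\partial\tilde\chi(w)\,dA(w).
$$
These symmetric matrices are analytic in $D_1$, locally bounded there uniformly in $n$, and real for real $z$. Adding \eqref{pair} to its conjugate gives
\begin{equation}\label{jump}
\iint_{\bbc}\phi N_n\,\bar\partial\tilde\chi\,dA=-R_n(\phi\chi)
\end{equation}
for polynomials $\phi$. The same computation, with the residue at $w=z$ included, gives
$$
Q_n(z)=N_n(z)-\frac1\pi R_n\Big(\frac\chi{z-\cdot}\Big),\qquad z\in D_1^+ .
$$
The last term tends to zero. Every locally uniform limit $Q$ of a subsequence therefore has $\det Q=1/4$ and $\Re Q\ge0$ in $D_1^+$, and by continuity also at $x_0$. It follows that $cI\le Q_n(x_0)\le CI$ for large $n$.

By equicontinuity there is a disc $D$ centered at $x_0$ on which, for large $n$, the quadratic polynomial $(1,-w)Q_n(z)(1,-w)^t$ has one root $\hat\zeta_n(z)$ in a fixed compact subset of $\bbh$ and the other root in a fixed compact subset of $-\bbh$. These roots are analytic in $z$.

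The identity \eqref{transport} holds for $N_n$ in both half-planes. Insert it into the integral that defines $Q_{n-1}$, and write $w=z+(w-z)$ and $w^2=z^2+(w-z)(w+z)$. By \eqref{jump},
$$
\hat A_nQ_{n-1}\hat A_n^t=Q_n+O(\tau_n\varrho_n)\ \text{ on }D,\qquad \varrho_n=|R_n(\chi)|+|R_n(x\chi)|\to0 .
$$
The point $\hat A_n\hat\zeta_{n-1}$ is a root of the polynomial attached to the left side. It thus lies within $O(\tau_n\varrho_n)$ of one of the two roots attached to $Q_n$. At $z=x_0$ it lies in $\bbh$, so by continuity that root is $\hat\zeta_n$ throughout $D$. The functions $\zeta_n=C_n^{-1}\hat\zeta_n$ then satisfy $\Im\zeta_n\asymp1/\tau_n$ and $|e_n|\le C\varrho_n$. Hence (ii) gives \eqref{crit}.

\emph{{\rm(iii)} implies {\rm(i)}.} Halve $D$ and put $\omega_n=1/\Im\zeta_n(x_0)$, so that $\sum\delta_n^2/\omega_n<\infty$. Fix $z\in D^+$. Then
$$
y\le\Im A_n\zeta_{n-1}\le\Im\zeta_n+|e_n|\le C\omega_n^{-1}+C\omega_n^{-1/2},
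$$
so $\omega$ is bounded. If $\omega$ were summable, then $\delta$ would be summable too. The distances $d(\ell_n,\zeta_n)$ would then be bounded and $\sum1/\Im\ell_n$ would converge, contrary to determinacy. Thus $\omega$ is a scale and $\|\delta\|<\infty$, and Theorem~\ref{dens}(b) applies.
\end{proof}

For a bounded Jacobi matrix $J$ with entries $a_n,b_n$, the sequences $C_n^{\pm1}$ and $1/\tau_n$ are bounded. With $h(t)={\rm p.v.}\int\chi(x)(t-x)^{-1}dx$, condition (ii) then says that $h(J)_{nn}$ and $2a_{n+1}h(J)_{n,n+1}-\int\chi$ belong to $\ell^2$.

\begin{thm}\label{stable}
Let $\log\mu'$ be integrable near $x_0$. Let $\tilde a_n,\tilde b_n$ define a determinate moment problem with measure $\tilde\mu$, and suppose that
$$
\sum\tau_n\big(|\tilde b_n-b_n|+\tau_{n-1}|\tilde a_n^2-a_n^2|\big)^2<\infty .
$$
Then $\log\tilde\mu'$ is integrable near $x_0$. In particular this holds whenever $\tilde a_n=a_n$ and $\sum(\tilde b_n-b_n)^2<\infty$.
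\end{thm}

\begin{proof}
Take $\zeta_n$ from Theorem~\ref{iff} with $\Im\zeta_n\asymp1/\tau_n$. Since $|1/\zeta_{n-1}|\le C\tau_{n-1}$, the same functions satisfy \eqref{crit} for the new coefficients. For the last statement, note that $\tau_n\le1$ and that a bounded perturbation preserves essential self-adjointness, and hence determinacy.
\end{proof}

\section{Unbounded Coefficients}

We now make the hypotheses explicit. Assume that
\begin{equation}\label{hyp}
\inf a_n>0,\qquad \frac{a_{n+1}}{a_n}\to1,\qquad \sum\frac1{a_n}=\infty .
\end{equation}
The last condition is Carleman's, and it implies determinacy. We use the blocks of the scale $\omega_n=1/a_n$. Fix an integer $q\ge1$, write $\Delta\bc_n=\bc_{n+1}-\bc_n$, and put
$$
\ep_n=\sum_{j=1}^q|\Delta^j\bc_n|^{q/j},\qquad \eta_k=\sum_{n\in I_k}\ep_n,\qquad
\Lambda=\Big\{x:\ \limsup_{n\to\infty}\frac{|x-b_n|}{2a_n}<1\Big\}.
$$
The set $\Lambda$ is open. It is all of $\bbr$ when $a_n\to\infty$ and $\limsup|b_n|/2a_n<1$.

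\begin{thm}\label{explicit}
Assume \eqref{hyp} and let $\mu_n'$ be as in \eqref{formula}. The following hold on compact subsets of $\Lambda$.

\noindent{\rm(a)} If $\eta_k\to0$, then $\mu_n'\to\mu'$ in measure.

\noindent{\rm(b)} If $\sum\eta_k^2<\infty$, in particular if $\sum a_n\ep_n^2<\infty$, then $\log\mu'\in L^1$ and $\log\mu_n'\to\log\mu'$ in $L^1$.

\noindent{\rm(c)} If $\sum\eta_k<\infty$, then $\mu$ is absolutely continuous, $\mu'$ is positive and continuous, and $\mu_n'\to\mu'$ uniformly.
\end{thm}

\begin{proof}
We use a scalar form of Stolz's iteration \cite{sto}. Fix $x_0\in\Lambda$ and let $\mathcal K$ be the compact set of limit points of $\bc_n$. In all three cases $\Delta^j\bc_n\to0$.

Say that a sequence has \emph{order} $m$ if, for large $n$ and $z$ near $x_0$, it equals $\Phi(z,\bc_n,\Delta\bc_n,\dots,\Delta^q\bc_n)$ for a function $\Phi$ with two properties. First, $\Phi$ is holomorphic near $\{x_0\}\times\mathcal K\times\{0\}$. Second, every monomial of its Taylor series in the differences has degree at least $m$, when the components of $\Delta^j\bc_n$ are given degree $j$.

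Orders add under multiplication, and a sequence of order $q$ is $O(\ep_n)$. Passing from $n$ to $n+1$ adds $\Delta^{j+1}\bc_n$ to $\Delta^j\bc_n$. Hence $\Delta$ raises the order by one, provided $\Phi$ does not involve $\Delta^q\bc_n$.

Put $\alpha_n=a_{n+1}/a_n$ and
$$
\mathcal E_n[\xi]=\alpha_n\xi_{n+1}+\frac1{\xi_n}-\frac{z-b_n}{a_n}.
$$
Let $\xi^0_n$ be the root in $\bbh$ of $\alpha_n\xi+1/\xi=(z-b_n)/a_n$. For large $n$ and $z$ near $x_0$ it stays in a compact subset of $\bbh$. It has order zero, and so does the reciprocal of $\alpha_n-(\xi_n^0)^{-2}$. The sequence $\mathcal E[\xi^0]=\alpha\Delta\xi^0$ has order one. Define
$$
\xi^{m+1}=\xi^m+h,\qquad h=-\frac{\mathcal E[\xi^m]}{\alpha-(\xi^0)^{-2}} .
$$
Then
$$
\mathcal E[\xi^{m+1}]=\alpha\Delta h+h\Big(\frac1{(\xi^0)^2}-\frac1{\xi^m\xi^{m+1}}\Big).
$$
By induction on $m\le q-1$, the sequence $\xi^m$ involves only the first $m$ differences, $\xi^m-\xi^0$ has order one, and $\mathcal E[\xi^m]$ has order $m+1$.

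Take $\zeta_n=a_{n+1}\xi^{q-1}_{n+1}$. Then $\Im\zeta_n\asymp a_n$ and $e_n=a_n\mathcal E_n[\xi^{q-1}]$, so $\delta_n\le C\ep_n$ and Theorem~\ref{dens} applies. By \eqref{pi}, $\pi\mu_n'=\Im\Pi_{n-1}(a_ne^{-i\theta_n})$. Therefore
$$
|\log(\mu_n'/\sigma_{n-1})|\le d(e^{i\theta_n},\xi_n^{q-1})\to0
$$
uniformly for real $x$ near $x_0$, and the theorem follows.
\end{proof}

Part (c) is the known case. For $q=1$ it contains the density theorem of \cite{ag}, whose hypotheses force Carleman's condition by \cite[Theorem~A]{st}. For general $q$ it is the density theorem of \cite{st} for period one and a determinate problem. The next result shows that the condition in (b) is optimal. Random signs were used for a similar purpose in \cite{kls1}.

\begin{thm}\label{sharp}
Let $a_n\to\infty$ satisfy \eqref{hyp}, and let $a_{n+1}/a_n$ and $1/a_n$ be of bounded variation. Let $\gamma_n\ge0$. If $\|\gamma\|<\infty$, then $\log\mu'\in L^1_{\rm loc}(\bbr)$ for every choice of $b_n$ with $|b_n|\le\gamma_na_n$, $n\ge1$. If $\|\gamma\|=\infty$, then some such choice makes $\mu$ purely singular.
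\end{thm}

\begin{proof}
The first statement is Theorem~\ref{explicit}(b) with $q=1$. Suppose that $\|\gamma\|=\infty$ and let $g_k=\min(1,\sum_{I_k}\gamma_n)$. Choose $h_k\in(0,1]$ with $h_k\to0$ and $\sum h_k^2g_k^2=\infty$.

Cut $I_k$ into at most $C/h_k$ intervals, on each of which $\sum_{i\le n}1/a_i$ varies by at most $h_k$. Split each interval by parity. On one of the resulting sets, say $S_k$, we can choose $0\le\gamma_n'\le\gamma_n$ with sum $\beta_k=ch_kg_k$. Thus $\beta_k\to0$ and $\sum\beta_k^2=\infty$. Let $s_k=\pm1$ be independent fair signs. Put $b_n=s_k\gamma_n'a_n$ on $S_k$ and $b_n=0$ elsewhere. For every choice of signs, Theorem~\ref{explicit}(a) applies with $\Lambda=\bbr$, and $\theta_n\to\pi/2$.

For real $x$ let $T_n={\rm diag}(a_{n+1}^{-1/2},a_{n+1}^{1/2})A_n\cdots A_1$. Then $|T_n(x-b_0,1)^t|^2=a_{n+1}(p_{n+1}^2+p_n^2)$. Changing $b_0$ changes $\{\mu'>0\}$ only by a null set. Apply Theorem~\ref{explicit}(a) with three values of $b_0$. It follows that on $\{\mu'>0\}$ the matrices $T_n^tT_n$ converge locally in measure to a positive definite limit.

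Let a superscript $0$ refer to the case $b_n\equiv0$. By Theorem~\ref{explicit}(c), for each $x$ there is a real matrix $P$ of determinant one with $(T_n^0P)^tT_n^0P\to I$. Write $T_n=T_n^0PY_n$. Then $Y_n^tY_n$ also converges locally in measure on $\{\mu'>0\}$ to a positive definite limit. Moreover
$$
Y_n=(I-b_n\mathcal Ju_nu_n^t)Y_{n-1},
$$
where $u_n^t$ is the second row of $A_n^0\cdots A_1^0P$.

Fix $x$. We have $a_n|u_n|^2\to1$ and $a_{n+1}u_{n+1}+a_nu_{n-1}=xu_n$. So the lines spanned by $u_{n-1}$ and $u_{n+1}$ meet at an angle $O(1/a_n)$, and the lines spanned by the $u_n$ with $n\in S_k$ agree up to $O(h_k)$. Hence, for large $k$, the product of the factors over $I_k$ is $I+s_kX_k+O(\beta_k^2)$ with an absolute implied constant. Here $X_k$ is not random and
$$
|X_k|\le2\beta_k,\qquad |X_k+X_k^t|=(1+o(1))\beta_k .
$$

Let $\varepsilon>0$ be a small absolute constant. Choose runs of consecutive blocks, tending to infinity, on each of which $\varepsilon^2/2\le\sum\beta_k^2\le\varepsilon^2$. Let $Z$ be the product over one run and let $Z_k$ be its partial products. By orthogonality of the signs, $\mathbb E|Z_k|^2\le C$, and then $\mathbb E|Z_k-I|^2\le C\varepsilon^2$. Since
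$$
Z-I-\sum s_kX_k=\sum s_kX_k(Z_{k-1}-I)+\sum O(\beta_k^2)Z_{k-1},
$$
we get $Z^tZ-I=\sum s_k(X_k+X_k^t)+O(\varepsilon^2)$ in mean. The Paley--Zygmund inequality gives $\mathbb P(|Z^tZ-I|\ge c\varepsilon)\ge c$ for all sufficiently late runs.

The event $G_{00}(x+i0)\in\bbh$ is unaffected by finitely many signs, so it is independent of $Z$. On the other hand $Z=Y_mY_n^{-1}$, where $n$ and $m$ are the ends of the run. Hence, for every choice of signs, $Z^tZ\to I$ locally in measure on $\{\mu'>0\}$. Integrating over $x$ in a bounded interval and over the signs, we conclude that $\mathbb P(G_{00}(x+i0)\in\bbh)=0$ for almost every $x$. Thus $\mu$ is almost surely singular.
\end{proof}

For example, let $a_n=n^\alpha$ with $0<\alpha<1$. Every diagonal with $|b_n|\le n^{-\beta}$ gives absolutely continuous spectrum filling $\bbr$ if and only if $\beta>(1-\alpha)/2$. Bounded variation covers all these diagonals only when $\beta>1-\alpha$. Taking $a_n=n$ and $\gamma_n=1/n$ shows that no unweighted condition $\sum|\Delta\bc_n|^p<\infty$ with $p>1$ guarantees absolutely continuous spectrum.

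We end with asymptotics for the polynomials. By Theorem~\ref{iff} they apply wherever the local Szeg\H o condition holds. Under the hypotheses of Theorem~\ref{explicit}(b) the phases are explicit.

\begin{thm}\label{asym}
Under the hypothesis of Theorem~\ref{dens}(b), put $\vartheta_j=\arg\zeta_{j-1}+\Re e_j/(2\Im\zeta_j)$. There is a real measurable function $\phi$ such that, in measure near $x_0$,
$$
\sqrt{\pi\mu'\Im\zeta_n}\ p_n-\sin\Big(\phi+\sum_{j=n_0+1}^n\vartheta_j\Big)\to0 .
$$
\end{thm}

\begin{proof}
Almost everywhere on $\bbr$ we have $\Im G_{n0}=\pi\mu'p_n$ and $\pi\mu'=|\Im r_n||G_{n0}|^2$. Hence $\sqrt{\pi\mu'|\Im r_n|}\,p_n=\sin\arg G_{n0}$. By the proof of Theorem~\ref{dens}(b), $d(r_n,\bar\zeta_n)\to0$ in measure. Put $\Psi_n=G_{n0}(r_n-\zeta_n)$. It is enough to show that $\arg\Psi_n+\sum_{j\le n}\vartheta_j$ converges in measure modulo $2\pi$.

Form $f_j$ and $S$ as before, with $r_j$ in place of $r_j^N$. The recurrence gives
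$$
\frac{\Psi_{j-1}}{\Psi_j}=\frac{\zeta_{j-1}}{a_j}\Big(1+\frac{e_j}{r_j-\zeta_j}\Big).
$$
By \eqref{partial}, $\arg(\Psi_n/\Psi_N)=\sum_{j=n+1}^N\vartheta_j+\Im S+O(E_n^2)$. It remains to show that $\Im S\to0$ in measure as $n,N\to\infty$.

The bound \eqref{sbound} passes to the limit, and \eqref{sumrule} and \eqref{entropy} give $\int\chi|\Re S|\,dx\le CE_n^2$. Take $\chi=1$ near $x_0$ and write
$$
S(z)=\frac1{\pi i}\int\frac{\chi(t)\Re S(t)}{t-z}\,dt+h(z).
$$
The boundary values of the integral are $O(E_n^2)$ in weak $L^1$ by Kolmogorov's theorem. The function $h$ is locally of class $H^2$ and has $\Re h=0$ on $\bbr$ near $x_0$, so it extends there by reflection. It is $O(E_n^2/|y|)$. Since $|h|^{1/2}$ is subharmonic and $|y|^{-1/2}$ is locally integrable, $h=O(E_n^2)$ near $x_0$. As $E_n\to0$, the proof is complete.
\end{proof}

We make no claim of almost everywhere convergence in Theorem~\ref{explicit}(b) or Theorem~\ref{asym}. On the unit circle, almost everywhere Szeg\H o asymptotics can fail by a recent example of Denisov; see the account in \cite{bn}.

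\end{document}
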